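\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\epf}{\hspace*{\fill}\mbox{\rule{1ex}{1.4ex}}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vac}{{\bf 1}}
\newcommand{\bh}{\bar h}
\newcommand{\bL}{\bar L}

\title{Degenerate Virasoro modules and the spectral gap\\ just above $c=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
It is conjectured that no unitary conformal field theory with discrete spectrum has central charge slightly larger than $1$. We prove this for every class of theories with a uniform spectral gap, without assuming rationality. More precisely, as $c\to1^+$ such a theory must acquire arbitrarily many scalar primary fields of arbitrarily small dimension. The proof uses the fusion rules of the degenerate modules $L(1,n^2)$.
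\end{abstract}

\section{Introduction}

Milas \cite{Mi} proved that the degenerate Virasoro modules $L(1,\frac{m^2}{4})$ fuse like the finite--dimensional representations of $\mathfrak{sl}(2,\C)$, and McRae \cite{Mc} determined the corresponding tensor category. Conformal field theory at $c=1$ is now well understood. For chiral theories see \cite{GR} and \cite{CGG}. For unitary full theories with discrete spectrum, Eberhardt and Levine \cite{EL} recently confirmed the list of Ginsparg \cite{Gi}. The case $c<1$ is classical (\cite{FQS}, \cite{CIZ}).

In this paper we pass to $c>1$, where no classification is known. The smallest known central charge above $1$ is $\frac87$. The {\em desert conjecture} (see \cite{KPV}) asserts that there is no unitary theory with discrete spectrum and $1<c<1+\epsilon$, for some $\epsilon>0$. This region has been studied by bootstrap methods in \cite{KPV} and \cite{BLLT}. A basic quantity there is the {\em gap}, the smallest positive eigenvalue of $L(0)+\bL(0)$. The modular bootstrap bound $\frac c6+\frac13$ on the gap, found numerically in \cite{CLWY}, tends to $\frac12$ as $c\to1$. This value is attained at $c=1$ by the $SU(2)_1$ model.

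We show that the gap must instead tend to zero. Below, a {\em theory} is a unitary full vertex operator algebra with a unique vacuum and a modular invariant partition function (Definition \ref{theory}).

\begin{theorem}\label{main}
For every $\delta>0$ and $N\geq1$ there is $\epsilon>0$ such that every theory with $1<c<1+\epsilon$ has at least $N$ scalar primary vectors with distinct dimensions in $(0,\delta)$.
\end{theorem}

\begin{corollary}\label{isolated}
For every $\delta>0$ there is $\epsilon>0$ such that every theory with gap at least $\delta$ and $|c-1|<\epsilon$ has $c=1$.
\end{corollary}

To our knowledge these results are new. We argue by contradiction, from a sequence of theories with $c\to1^+$ and a fixed gap. There are two difficulties.
\begin{itemize}
\item Nothing is assumed about the structure constants, so the sequence need not converge a priori.
\item The expected limit, a free boson, is a consistent theory. A contradiction has to come from the way in which the limit is approached.
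\end{itemize}

In Section 4, modular invariance and integrality produce an almost conserved current. In Section 5 we show that the almost holomorphic fields converge to a lattice vertex operator algebra. In Section 6 their small right conformal weights, suitably rescaled, define an operator on this algebra. The fusion rules of \cite{Mi} force it to be a second order differential operator on a quotient of $SO(3)$. Its spectrum is then incompatible with the irreducibility of Verma modules for $c>1$. This settles $N=1$, and Section 7 gives the general case.

Several ideas come from earlier work. Limits of conformal field theories appear in \cite{KS} and \cite{RW}. Lemma \ref{count} adapts an argument from \cite{HKS}. The use of Cohen's idempotent theorem for measures with discrete Fourier transform is due to Meyer \cite{Me}, and such measures were applied to $c=1$ in \cite{EL}. Proposition \ref{bounded} is in the spirit of \cite{Go}. The use of vectors that become null in a limit is the multiplet recombination of \cite{RT}. Proposition \ref{tower} is a form of a phenomenon found by Ooguri and Wang \cite{OW}.

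\noindent {\em n.b.} We do not prove the full desert conjecture. A sequence with $c\to1^+$ whose gap closes is not excluded, and our $\epsilon$ is not effective.

\section{Representations of the Virasoro algebra near the level $c=1$}

Put $\varphi(q)=\prod_{n\geq1}(1-q^n)$. We recall the characters ${\rm tr}\,q^{L(0)}$ from \cite{KR}. For $c>1$ the character of $L(c,h)$ is $q^h/\varphi$ if $h>0$ and $(1-q)/\varphi$ if $h=0$. The character of $L(1,\frac{m^2}4)$ is $(q^{m^2/4}-q^{(m+2)^2/4})/\varphi$. Every other $L(1,h)$ is a Verma module.

Let $c_k>1$, $c_k\to1$ and $h_k\to h$, where the $h_k$ are all zero or all positive. Choose an orthonormal basis in each level of $L(c_k,h_k)$. The dimensions of the levels do not depend on $k$, and the matrices of $L(n)$ are bounded in $k$ by the linear energy bound \cite{GW}. Along a subsequence they converge to a unitary representation with $c=1$, which we call the limit.

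\begin{proposition}\label{split}
The limit of $L(c_k,0)$ is $L(1,0)$. If $h_k>0$ and $h=n^2$ with $n\in\mathbb N$, the limit of $L(c_k,h_k)$ is $\bigoplus_{m\geq n}L(1,m^2)$.
\end{proposition}
{\em Proof:} The limit is completely reducible, so it is determined by its character. \epf

We need the following part of the fusion rules \cite[Proposition 3.2]{Mi}. It is trivial when $mn=0$.

\begin{proposition}\label{fusion}
Let $m,n$ be nonnegative integers. If there is a nonzero intertwining operator of type $\binom{L(1,h)}{L(1,m^2)\ L(1,n^2)}$, then $h$ is the square of an integer.
\end{proposition}

Let $V_{L_l}$ be the vertex operator algebra of the lattice $\sqrt{2l}\,\Z$. The group $G=SO(3)$ acts on $V_{L_1}$ by unitary automorphisms. By \cite{DG},
\begin{equation}\label{DG}
V_{L_1}\cong\bigoplus_{n\geq0}L(1,n^2)\otimes E_n,
\end{equation}
where $E_n$ is the irreducible $G$--module of dimension $2n+1$. Moreover $V_{L_4}=V_{L_1}^{\Z/2\Z}$, and $V_{L_1}^{SO(2)}$ is the Heisenberg algebra $M(1)$. If $J$ is the normalized generator of $M(1)$, then the primary vectors of weight $4$ in $M(1)$ are the multiples of
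$$W_J=\Big(J(-1)^4-2J(-3)J(-1)+\tfrac32J(-2)^2\Big)\vac .$$

\begin{proposition}\label{lattice}
Let $V$ be a unitary vertex operator algebra with $c=1$, $V_0=\C\vac$ and $V_1\neq0$. Suppose that $V$ has two linearly independent primary vectors of weight $4$. Then $V$ is unitarily isomorphic to $V_{L_1}^H$ for a subgroup $H\subset G$ of order $1$ or $2$.
\end{proposition}
{\em Proof:} Let $J\in V_1$ be a Hermitian unit vector. The Virasoro vector $\omega-\frac12J(-1)^2\vac$ has central charge $0$, hence norm $0$. So $V$ is a simple conformal extension of $M(1)$ by Fock modules, and is therefore $M(1)$ or some $V_{L_l}$ \cite{LX}. The unitary structure is unique up to an automorphism \cite{CKLW}.

The nonzero charges in $V_{L_l}$ give Fock modules of lowest weight $lj^2$, $j\geq1$. By the character formulas, such a module contains a primary vector of weight $4$ only if $lj^2\in\{1,4\}$. Hence $l=1$ or $l=4$. \epf

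\section{Full vertex operator algebras}

\subsection{Definitions}

We use unitary full vertex operator algebras as defined in \cite{AMT} (cf. \cite{HK}). Such an algebra is a space $F=\bigoplus F_{h,\bh}$ with $h,\bh\geq0$ and $h-\bh\in\Z$. The sum over $h+\bh\leq E$ is finite--dimensional for each $E$. The space carries a vacuum $\vac$, an inner product, two commuting unitary Virasoro actions $L(n)$, $\bL(n)$, and vertex operators $Y(a,z)$, which are series in $z$ and $\bar z$. The main axiom says that the matrix coefficients of
$$Y(a,z_1)Y(b,z_2),\qquad Y(b,z_2)Y(a,z_1),\qquad Y(Y(a,z_1-z_2)b,z_2)$$
converge in their usual domains to one real analytic function. We call $h+\bh$ the {\em dimension} and $h-\bh$ the {\em spin}.

\begin{definition}\label{theory}
{\em A {\em theory} of central charge $c$ is a unitary full vertex operator algebra with $F_{0,0}=\C\vac$ and with both central charges equal to $c$, such that
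$$Z(\tau)={\rm tr}_F\,q^{L(0)-c/24}\bar q^{\bL(0)-c/24},\qquad q=e^{2\pi i\tau},$$
converges on the upper half--plane and satisfies $Z(-1/\tau)=Z(\tau)$.}
\end{definition}

A unit vector $a\in F_{h_a,\bh_a}$ will be called {\em real} if it is quasi--primary and Hermitian in the sense of \cite{AMT}. It then satisfies
\begin{equation}\label{adjoint}
Y(a,r)^*=r^{-2(h_a+\bh_a)}Y(a,1/r)\qquad(r>0).
\end{equation}
The spaces of primary and of quasi--primary vectors of a given weight have orthonormal bases of real vectors. Correlation functions of at most four real vectors are symmetric and M\"obius covariant \cite{Mo}.

\subsection{Four--point functions}

For real $a_1,\dots,a_4$ of weights $(h_i,\bh_i)$ put
$$\Phi_{1234}(z,\bar z)=\langle a_4,Y(a_3,1)Y(a_2,z)a_1\rangle .$$
This function is real analytic on $\C\setminus\{0,1\}$ and satisfies the crossing relations
\begin{equation}\label{cross}
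\begin{split}
\Phi_{1234}(z,\bar z)&=\pm\,\Phi_{3214}(1-z,1-\bar z)\\
&=z^{h_4-h_1-h_2-h_3}\,\bar z^{\bh_4-\bh_1-\bh_2-\bh_3}\,\Phi_{1324}(1/z,1/\bar z).
\end{split}
\end{equation}
For real $a,b$ define $\psi^{ab}_{h,\bh}\in F_{h,\bh}$ by
\begin{equation}\label{psi}
e^{-\rho L(-1)-\bar\rho\bL(-1)}Y(b,2\rho)a=\sum_{h,\bh}\psi^{ab}_{h,\bh}\,\rho^{h-h_a-h_b}\bar\rho^{\bh-\bh_a-\bh_b}.
\end{equation}
The left side is $Y(b,\rho)Y(a,-\rho)\vac$. The map $\rho\mapsto z=4\rho/(1+\rho)^2$ identifies the unit disc with $\C\setminus[1,\infty)$. The next lemma is standard \cite{PRER}.

\begin{lemma}\label{rho}
For $0<|\rho|<1$ we have an absolutely convergent expansion
$$\Phi_{1234}(z,\bar z)=e(\rho)\,\bar e(\bar\rho)\sum_{h,\bh}\langle\psi^{a_4a_3}_{h,\bh},\psi^{a_1a_2}_{h,\bh}\rangle\,\rho^h\bar\rho^{\bh}.$$
Here
$$e(\rho)=2^{h_3+h_4-h_1-h_2}\rho^{-h_1-h_2}(1-\rho)^{h_1-h_2-h_3+h_4}(1+\rho)^{h_1+3h_2+h_3-h_4},$$
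and $\bar e$ is given by the same formula with $\bh_i$ in place of $h_i$.
\end{lemma}
{\em Proof:} For small $\rho$ this is covariance under the M\"obius map taking $(-\rho,\rho,1,-1)$ to $(0,z,1,\infty)$. If $a_3=a_2$ and $a_4=a_1$, the coefficients are nonnegative and the sum continues analytically along $0<\rho<1$. By Landau's theorem on Dirichlet series it converges there. The general case follows by the Cauchy--Schwarz inequality and analytic continuation. \epf

The series still converges if $\bar\rho$ is replaced by an independent variable $\sigma$ in the unit disc. We write $\Phi_{1234}(z,w)$ for the result, where $w=4\sigma/(1+\sigma)^2$. The relations (\ref{cross}) persist by analytic continuation. For $0<r,s<1$ put
$$S^{ab}(r,s)=\sum_{h,\bh}\|\psi^{ab}_{h,\bh}\|^2r^hs^{\bh},\qquad B(a)=S^{aa}(\tfrac12,\tfrac12).$$

\begin{lemma}\label{estimate}
Let $a,b$ be real vectors of dimension at most $E$, and let $r,s$ lie in a compact subset of $(0,1)$. Then
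$$S^{ab}\leq C\sqrt{B(a)B(b)},\qquad \partial_sS^{ab}\leq C(\bh_a+\bh_b)\sqrt{B(a)B(b)},$$
where $C$ depends only on $E$ and the compact set.
\end{lemma}
{\em Proof:} The map $z\mapsto1-z$ corresponds to a decreasing involution $r\mapsto r'$ of $(0,1)$. For four copies of $a$, crossing gives
$$e(r)\bar e(s)S^{aa}(r,s)=e(r')\bar e(s')S^{aa}(r',s').$$
The function $S^{aa}$ is nondecreasing in each variable. Therefore
$$0\leq\partial_s\log S^{aa}(r,s)\leq\partial_s\log\big(\bar e(s')/\bar e(s)\big)\leq C\bh_a .$$
In the same way $0\leq\partial_r\log S^{aa}\leq Ch_a$. This proves both bounds for $a=b$.

In general, crossing for $\Phi_{abba}$ gives
$$S^{ab}(r,s)=K(r,s)\sum\langle\psi^{aa}_{h,\bh},\psi^{bb}_{h,\bh}\rangle\,r'^{\,h}s'^{\,\bh},$$
with $|K|\leq C$ and $|\partial_sK|\leq C(\bh_a+\bh_b)$. Apply the Cauchy--Schwarz inequality to this series and to its derivative in $s$. \epf

\section{The limit spectrum}

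In Sections 4--6 we suppose that Theorem \ref{main} fails for $N=1$. A vector of dimension less than $1$ is scalar and primary. So there are $\delta\in(0,1)$ and theories $F^k$ with gap at least $\delta$, with $1<c_k<\frac32$ and $c_k\to1$. We pass to subsequences freely, using the diagonal procedure, and often omit the index $k$.

\subsection{Counting primary vectors}

Put $\xi=(c-1)/24$. Let $\theta_h(s)=e^{-2\pi sh}$ for $h>0$, and let $\theta_0(s)=1-e^{-2\pi s}$. Summing over an orthonormal basis of real primary vectors $p$, define
$$\Theta_k(s,t)=e^{2\pi\xi(s+t)}\sum_p\theta_{h_p}(s)\theta_{\bh_p}(t),\qquad s,t>0.$$
This is $\eta(is)\eta(it)$ times the partition function, with $\tau$ and $-\bar\tau$ continued independently to $is$ and $it$. Modular invariance gives
\begin{equation}\label{S}
\Theta_k(1/s,1/t)=\sqrt{st}\,\Theta_k(s,t).
\end{equation}

\begin{lemma}\label{count}
There is $\beta_0$ such that $\Theta_k(1/\beta,1/\beta)\leq2\beta e^{4\pi\xi\beta}$ for all $\beta\geq\beta_0$ and all large $k$.
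\end{lemma}
{\em Proof:} Assume $\xi\leq\delta/4$ and $\beta\geq1$. A primary vector $p\neq\vac$ has dimension at least $\delta$, and at most one of its weights is zero. Since $1-e^{-2\pi/\beta}\geq1/(2\beta)$, its term in $\Theta_k(\beta,\beta)$ is at most $2\beta e^{-\pi\delta(\beta-1/\beta)}$ times its term in $\Theta_k(1/\beta,1/\beta)$. By (\ref{S}),
$$\Theta_k(\beta,\beta)\leq e^{4\pi\xi\beta}+2\beta^2e^{-\pi\delta(\beta-1/\beta)}\Theta_k(\beta,\beta).$$
For large $\beta$ the last coefficient is at most $\frac12$. Use (\ref{S}) once more. \epf

Hence $\sum_pe^{-2\pi s(h_p+\bh_p)}$ is bounded in $k$ for each $s>0$. We label the primary vectors in order of dimension and discard the labels whose dimension tends to infinity. Along a subsequence the weights of each remaining $p$ converge, and each weight is eventually zero or eventually positive. Only finitely many limit weights lie in any bounded set.

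Let $F^\infty$ be the direct sum of the limits, in the sense of Section 2, of the modules generated by these $p$. The chosen orthonormal bases identify each vector of $F^\infty$ with a sequence of vectors in the $F^k$. Finally, $\Theta_k$ converges to a function $\Theta$ which satisfies (\ref{S}) and $\Theta(s,s)=O(1/s)$ as $s\to0$.

\subsection{An almost conserved current}

\begin{proposition}\label{current}
The weights of some primary vector $p$ tend to $(1,0)$.
\end{proposition}
{\em Proof:} Expand $\Theta$ in monomials $e^{-2\pi(sh+t\bh)}$. Replace each monomial by one quarter of the sum of the point masses at $(\pm\sqrt{2h},\pm\sqrt{2\bh})$. This gives a signed measure $\mu=\sum a(\lambda)\delta_\lambda$ on $\R^2$ with locally finite support. It is even in each variable, $4a$ is integer valued, and
$$\Theta(s,t)=\int e^{-\pi sx^2-\pi ty^2}d\mu(x,y).$$
Suppose that exactly $m$ primary vectors have limit weight $(1,0)$. Only the vacuum has limit weight $(0,0)$, so $a(\sqrt2,0)=(m-1)/2$. It is therefore enough to prove that $a\geq0$.

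Negative masses come only from the factors $\theta_0$, so they lie on the four lines $|x|=\sqrt2$, $|y|=\sqrt2$. The number of $p$ with $h_p=0$ and $\bh_p\leq R^2$ is at most a constant times
$$\Theta(1,R^{-2})=R\,\Theta(1,R^2)=O(R).$$
The same holds with the two weights exchanged. Together with $\Theta(s,s)=O(1/s)$, this shows that $|\mu|$ has mass $O(R^2)$ on the disc of radius $R$.

By (\ref{S}), $\mu$ and its Fourier transform $\hat\mu$ agree on all Gaussians $e^{-\pi sx^2-\pi ty^2}$. Differentiating in $s$ and $t$, they agree on all Hermite functions that are even in each variable. Thus $\hat\mu=\mu$, and
$$a(\lambda)=\lim_{R\to\infty}R^{-2}\int e^{-\pi|\zeta|^2/R^2}e^{2\pi i\lambda\cdot\zeta}\,d\mu(\zeta).$$
The measures on the right have bounded total variation. So $a$ is the Fourier--Stieltjes transform of a measure on the Bohr compactification of $\R^2$.

By Cohen's idempotent theorem \cite[Chapter 3]{Ru}, an integer valued transform of this kind is a finite linear combination of indicator functions of cosets of subgroups. Collecting commensurable subgroups, we get a finite sum $a=\sum a_i$. Each $a_i\neq0$ is invariant under a subgroup $H_i\subset\R^2$ and is supported on finitely many of its cosets. The $H_i$ are pairwise incommensurable.

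We claim that every $H_i$ is discrete. Otherwise choose a nondiscrete $H_i$ that is maximal for inclusion up to finite index. Let $X$ be a coset of $H_i$ on which $a_i\neq0$. On $X$ we have $a\neq0$ outside finitely many, say $d$, cosets of subgroups of infinite index in $H_i$. A group is never a finite union of such cosets. So there are $t_0,\dots,t_d\in H_i$ that are pairwise incongruent modulo each of these subgroups. For each $x\in X$, some $x+t_j$ then lies in the support of $a$. This makes $X$ locally finite, a contradiction.

The Fourier transform of $\sum_\lambda a_i(\lambda)\delta_\lambda$ is atomic if $H_i$ has rank $2$, and has no atoms otherwise. Since $\hat\mu$ is atomic, the terms of rank less than $2$ sum to zero, and we discard them. Now each coset of a lattice $H_i$ meets the supports of the other $a_j$ inside finitely many lines. It therefore contains a point that avoids these lines and the four lines above. At this point $a_i=a\geq0$. Hence every $a_i$ is nonnegative, and so is $a$. \epf

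\section{The limit vertex operator algebra}

Let $V=\bigoplus_{n\geq0}V_n$, where $V_n=F^\infty_{n,0}$. It is the direct sum of the limits of the left Virasoro modules generated by those $p$ with $\bh_p\to0$. We have $V_0=\C\vac$ because of the gap, and $V_1\neq0$ by Proposition \ref{current}. In these left modules we choose orthonormal bases that consist of real vectors and their normalized $L(-1)$--descendants. We call these real vectors {\em basic}.

\subsection{Bounds on the structure constants}

\begin{proposition}\label{bounded}
For every basic vector $u$, the sequence $B(u)$ is bounded.
\end{proposition}
{\em Proof:} We use induction on the limit weight $n$ of $u$. For $n=0$, $u$ is the vacuum. Let $n\geq1$, and suppose that $B=B(u)\to\infty$ along a subsequence.

Lemmas \ref{rho} and \ref{estimate} give $|\Phi_{1234}|\leq C\prod_iB(a_i)^{1/4}$ locally uniformly in $(z,w)$. Consider a four--point function whose entries are $u$ or vectors of $V$ of smaller weight, with at least one of the latter. It is $o(B)$, together with its derivatives. We call such terms negligible.

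By Lemma \ref{estimate}, a subsequence of $S^{uu}/B$ converges to a nonzero series with nonnegative coefficients. The limit does not depend on $s$, since $\bh_u\to0$. Hence $\Phi_{uuuu}/B$ converges to a function
$$\Phi(z)=z^{m-2n}(A+O(z)),\qquad A>0,\quad m\in\Z .$$
We claim that $m\geq n$. If $v$ is basic of smaller weight than $u$, then
$$|\langle v,Y(u,1)u\rangle|=|\langle u,Y(v,1)u\rangle|\leq C\,S^{uv}(\tfrac12,\tfrac12)^{1/2}=O(B^{1/4}).$$
So the vectors $\psi^{uu}$ of limit weight $(j,0)$ with $j<n$ have squared norm $o(B)$. This proves the claim.

Since $\Phi(z)=\Phi(1-z)$, we have
$$g(z_1,z_2):=\lim B^{-1}\langle u,Y(u,z_1)Y(u,z_2)u\rangle=(z_1-z_2)^{m-2n}\tilde g(z_1,z_2),$$
where $\tilde g$ is holomorphic near $(1,1)$ and $\tilde g(z,z)=Az^{-m}$.

The vectors $L(j)u$, $j>0$, have smaller weight than $u$. Up to negligible terms, the commutator with $L(j)$ therefore acts on $Y(u,z_1)Y(u,z_2)$ as
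$$\ell_j=\sum_{i=1,2}\big(z_i^{j+1}\partial_{z_i}+(j+1)nz_i^j\big).$$
Let $b,b'$ run over $u$ and $L(-3)u$. Since $[L(3),L(-3)]=6L(0)+2c$, the matrix $B^{-1}\langle b,Y(u,z_1)Y(u,z_2)b'\rangle$ converges to
$$\begin{pmatrix}g&-\ell_{-3}g\\ \ell_3g&(6n+2-\ell_3\ell_{-3})g\end{pmatrix}.$$
By (\ref{adjoint}) this matrix is positive semidefinite at $(z_1,z_2)=(1/r,r)$, $0<r<1$.

On the coefficient $\tilde g(z,z)$ of $(z_1-z_2)^{m-2n}$, the operator $\ell_j$ acts as $z^{j+1}\partial_z+(j+1)mz^j$. Letting $r\to1$, we find that
$$\begin{pmatrix}1&3m\\3m&9m^2-9m+6n+2\end{pmatrix}$$
is positive semidefinite. Its determinant is $6n+2-9m$, which is negative because $m\geq n\geq1$. \epf

\subsection{Identification of the limit}

\begin{proposition}\label{voa}
Along a subsequence, the vertex operators converge and make $V$ a unitary vertex operator algebra of central charge $1$.
\end{proposition}
{\em Proof:} Let $a,b$ be basic. By Proposition \ref{bounded} and Lemma \ref{estimate}, the vectors $\psi^{ab}_{h,\bh}$ are bounded. Those with nonzero limit right weight tend to $0$. By (\ref{psi}) the same holds for the coefficients of $Y(b,z)a$. The $L(-1)$--derivative formulas extend this to all $a,b\in V$. We obtain a limit $Y:V\otimes V\to V((z))$. The vacuum, translation, Virasoro and unitarity axioms pass to the limit coefficient by coefficient.

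The tails in Lemma \ref{rho} are uniformly small, since Lemma \ref{estimate} also holds at larger radii. So for basic vectors $\Phi_{1234}$ converges to a function $\Phi(z)$ of $z$ alone. It is meromorphic on the first of the domains
\begin{equation}\label{domains}
\C\setminus[1,\infty),\qquad\C\setminus(-\infty,0],\qquad\mathbb P^1\setminus[0,1].
\end{equation}
By (\ref{cross}) it continues meromorphically to the other two. These domains cover $\mathbb P^1$ and their pairwise intersections are connected. Hence $\Phi$ is rational, with poles only at $0,1,\infty$. The pole at $1$ has order at most $h_2+h_3$. The expansions at $0$ and $\infty$ are the two products of the limit vertex operators. This is locality. \epf

\begin{lemma}\label{parity}
Let $J$ be a real primary vector of limit weight $(1,0)$. The limit of its left module contains a primary vector $v\neq0$ of weight $4$, and $v\notin\C W_J$.
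\end{lemma}
{\em Proof:} The vector $v$ exists by Proposition \ref{split}. In $F^k$ the vector $J$ has spin $1$, so skew--symmetry gives
$$\langle J,Y(J,z)J\rangle=\langle J,Y(J,-z)J\rangle=-\langle J,Y(J,z)J\rangle .$$
This coefficient is therefore zero. By the Virasoro commutator formula, $Y(J,z)J$ is orthogonal to the whole module generated by $J$. In the limit we get $\langle v,J(-3)J\rangle=0$. On the other hand $\langle W_J,J(-3)J\rangle=-6$. \epf

Proposition \ref{lattice} now gives
\begin{equation}\label{VH}
V=V_{L_1}^H=\bigoplus_{n\geq0}L(1,n^2)\otimes E_n^H,\qquad |H|\leq2 .
\end{equation}
In both cases $V$ is generated by its vectors of weight at most $4$.

\section{The twist operator}

\subsection{Definition}

Let $\gamma=\gamma_k$ be the largest right weight $\bh_p$ among the primary vectors of limit weight $(n,0)$ with $n\leq4$. Then $\gamma\to0$.

Also $\gamma>0$. Otherwise $F^k$ contains a holomorphic real current $J$. Then $\omega-\frac12J(-1)^2\vac$ generates a unitary Virasoro representation of central charge $c_k-1\in(0,\frac12)$, which is impossible by \cite{FQS}.

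For each $p$ with $\bh_p\to0$, put $\lambda_p=\lim\bh_p/\gamma\in[0,\infty]$.

\begin{lemma}
Every $\lambda_p$ is finite.
\end{lemma}
{\em Proof:} Let $V'\subset V$ be the sum of the limit modules with $\lambda_p<\infty$. For basic $a,b\in V'$, Lemma \ref{estimate} gives
\begin{equation}\label{small}
\sum\bh\,\|\psi^{ab}_{h,\bh}\|^2r^hs^{\bh}=O(\gamma).
\end{equation}
So the components of $\psi^{ab}$ in modules with $\lambda_p=\infty$ tend to zero. Thus $V'$ is a subalgebra, and it contains the generators of $V$. \epf

The {\em twist operator} $\Lambda=\lim\bL(0)/\gamma$ acts on the limit module of $p$ as the scalar $\lambda_p$. It is nonzero and nonnegative, and it kills $\vac$. It is symmetric for both the inner product and the invariant bilinear form. It commutes with the Virasoro algebra, so it acts on each space $E_n^H$ in (\ref{VH}). Proposition \ref{split} gives the following property.
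\begin{equation}\label{nested}
\mbox{For $n\geq1$, every eigenvalue of $\Lambda$ on $E_n^H$ is an eigenvalue on $E_{n+1}^H$.}
\end{equation}

Let $\mathcal O=\bigoplus_nE_n^*\otimes E_n^H$ be the algebra of $G$--finite functions on $G/H$. Sending $a$ to the function $g\mapsto ga$ identifies $V$ with the vertex algebra $(V_{L_1}\otimes\mathcal O)^G$. By (\ref{DG}), $\Lambda$ is the restriction of $1\otimes D$, where $D$ is the operator on $\mathcal O$ that acts as $\Lambda$ on each factor $E_n^H$.

\subsection{A second order identity}

The fusion rules enter through the next lemma.

\begin{lemma}\label{integer}
For basic $a,b$ the vectors $(\bh/\gamma)^{1/2}\psi^{ab}_{h,\bh}$ are bounded. They tend to zero unless their limit weights are integers.
\end{lemma}
{\em Proof:} Boundedness is (\ref{small}). Fix $y\notin\Z$, and let $\Pi$ be the projection onto the components of limit right weight $y$. It commutes with all $L(n)$. By (\ref{psi}) and (\ref{small}), the coefficients of $\gamma^{-1/2}\Pi Y(b,z)a$ are bounded for basic $a,b$. Hence they are bounded for all $a,b\in V$.

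Drop the power of $\bar z$ and pass to the limit. Each of the Virasoro commutator, iterate and derivative formulas involves finitely many coefficients, so it survives. We obtain an intertwining operator $V\otimes V\to\Pi F^\infty\{z\}$ for $L(1,0)$.

Spins are integers, so $\Pi F^\infty$ is a direct sum of modules $L(1,h)$ with $h\notin\Z$. By (\ref{VH}) and Proposition \ref{fusion}, the intertwining operator is zero. Now use (\ref{psi}) again. \epf

Let $a_1,\dots,a_4$ be basic, with $\Lambda a_i=\lambda_ia_i$, and let $\Phi(z)$ be their four--point function in $V$. Put
\begin{align*}
\Phi^{12}&=\langle a_4,Y(a_3,1)\Lambda Y(a_2,z)a_1\rangle,\\
\Phi^{23}&=\langle a_4,Y(\Lambda Y(a_3,1-z)a_2,z)a_1\rangle,\\
\Phi^{13}&=\langle a_4,Y(a_2,z)\Lambda Y(a_3,1)a_1\rangle .
\end{align*}
Since $\Lambda=1\otimes D$, these are finite sums of correlation functions of $V_{L_1}$. We regard them as rational functions.

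\begin{proposition}\label{identity}
We have $\Phi^{12}+\Phi^{23}+\Phi^{13}=(\lambda_1+\lambda_2+\lambda_3+\lambda_4)\Phi$.
\end{proposition}
{\em Proof:} Fix $z$ in the upper half--plane. For $w$ in the lower half--plane consider
$$f_k(w)=\gamma^{-1}\partial_w\Phi_{1234}(z,w).$$
Differentiate the expansion of Lemma \ref{rho}. The derivative of $\bar e$ contributes $\Phi_{1234}\,\gamma^{-1}\partial_w\log\bar e$. This converges to a function that is meromorphic on $\C\setminus[1,\infty)$, with only a simple pole at $0$ of residue $-(\lambda_1+\lambda_2)\Phi$. The remaining contribution is
$$e(\rho)\,\bar e(\sigma)\,\frac{\partial_w\sigma}{\sigma}\sum_{h,\bh}\frac{\bh}{\gamma}\,\langle\psi^{a_4a_3}_{h,\bh},\psi^{a_1a_2}_{h,\bh}\rangle\,\rho^h\sigma^{\bh}.$$
By (\ref{small}) this series is bounded and has uniformly small tails, so it converges along a subsequence. By Lemma \ref{integer} its limit is a power series in $\sigma$. The constant term comes from $V$, where $\bh/\gamma$ tends to $\Lambda$.

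Hence $f=\lim f_k$ extends meromorphically to $\C\setminus[1,\infty)$. Its only pole there is at $0$, is at most simple, and has residue
$$\Phi^{12}-(\lambda_1+\lambda_2)\Phi .$$
Apply the same argument to the other two expressions in (\ref{cross}). It extends $f$ to the other two domains (\ref{domains}). At $w=1$ we find at most a simple pole, with residue $\Phi^{23}-(\lambda_2+\lambda_3)\Phi$. At infinity we find
$$f(w)=\big((\lambda_4-\lambda_2)\Phi-\Phi^{13}\big)w^{-1}+O(w^{-2}).$$
The three extensions agree on the lower half--plane, hence on the connected pairwise intersections of the domains. So $f$ is rational. The residue theorem gives the identity. \epf

Let $S_1,S_2,S_3$ be the Hermitian spin operators on $E_n$, with $\sum S_i^2=n(n+1)$.

\begin{proposition}\label{quadratic}
There is a nonzero, real, positive semidefinite, $H$--invariant symmetric matrix $A$ such that $\Lambda=\sum_{i,j}A_{ij}S_iS_j$ on every $E_n^H$.
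\end{proposition}
{\em Proof:} For $f_1,f_2,f_3\in\mathcal O$ put
\begin{align*}
T(f_1,f_2,f_3)={}&f_3D(f_1f_2)+f_1D(f_2f_3)+f_2D(f_1f_3)-D(f_1f_2f_3)\\
&-f_2f_3Df_1-f_1f_3Df_2-f_1f_2Df_3 .
\end{align*}
Since $\Lambda$ commutes with the Virasoro algebra, Proposition \ref{identity} extends by covariance to all vectors of $V$ and all positions. Write $a_i=\sum x_i\otimes f_i\in(V_{L_1}\otimes\mathcal O)^G$. The identity becomes
$$\sum Y(x_3,z_3)Y(x_2,z_2)x_1\otimes T(f_1,f_2,f_3)=0 .$$
In a simple vertex operator algebra the map $x\otimes x'\mapsto Y(x,z)x'$ is injective (\cite{DM}, cf. \cite[Proposition 4.2]{Mi}). Using this twice, we get
$$\sum x_3\otimes x_2\otimes x_1\otimes T(f_1,f_2,f_3)=0 .$$
Every $E_n$ occurs in $V_{L_1}$, so $T=0$.

Together with $D1=0$, this says that $[[D,f_1],f_2]$ is a multiplication operator. So $D$ is a $G$--invariant differential operator of order at most $2$ on $G/H$, without constant term. As $H$ is finite, it has a unique expression
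$$\sum A_{ij}S_iS_j+\sum b_iS_i,$$
with $A$ symmetric and with $A$ and $b$ invariant under $H$. The $S_i$ are skew for the invariant bilinear form and $\Lambda$ is symmetric, so $b=0$. Since $\Lambda$ is Hermitian, $A$ is real. Finally, $D$ is a nonnegative operator on the compact manifold $G/H$. So its principal symbol $A$ is positive semidefinite. \epf

\subsection{The gap}

\begin{theorem}\label{gap}
Theorem \ref{main} holds for $N=1$.
\end{theorem}
{\em Proof:} We show that the matrix $A$ cannot exist.

Suppose that $A$ has rank at least $2$. In a suitable orthonormal frame, and for some $\alpha>0$,
$$\Lambda\geq\alpha(S_1^2+S_2^2)=\alpha\big(n(n+1)-S_3^2\big)\geq\alpha n\quad\mbox{on }E_n^H .$$
But $E_1^H\neq0$, and by (\ref{nested}) its eigenvalues occur on every $E_n^H$. This is a contradiction.

Suppose that $A$ has rank $1$. Then $\Lambda=\alpha S_3^2$ in a suitable frame, and $H$ preserves the third axis. The kernel of $S_3$ in $E_n$ is a line. A rotation about the axis fixes this line pointwise, and a rotation reversing the axis acts on it by $(-1)^n$. So $0$ is an eigenvalue on $E_2^H$. By (\ref{nested}) it is an eigenvalue on $E_3^H$, and hence no element of $H$ reverses the axis. It follows that
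$$\ker\Lambda=V_{L_1}^{SO(2)}=M(1).$$
In particular $\Lambda$ has a kernel on $V_1$. So $\lambda_J=0$ for some real primary vector $J$ of limit weight $(1,0)$, and $J$ generates this $M(1)$. The whole limit module of $J$ lies in $\ker\Lambda$. Its primary vector of weight $4$ is therefore a multiple of $W_J$. This contradicts Lemma \ref{parity}. \epf

\section{The tower of light fields}

The next result holds for every central charge.

\begin{proposition}\label{tower}
For every $\delta\in(0,1)$ there is $\delta'\in(0,\delta)$ with the following property. If a theory has a primary vector of dimension $\Delta\in(0,\delta')$, then it has one with dimension in $(\Delta,\delta)$.
\end{proposition}
{\em Proof:} Otherwise there are theories with real scalar vectors $\phi$ of weight $(h,h)$, $h\to0$, and with no dimension in $(2h,\delta)$. For $0<z,w<1$ we use the standard decomposition under the M\"obius group,
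$$\Phi_{\phi\phi\phi\phi}=(zw)^{-2h}\mathcal G,\qquad\mathcal G=\sum a_{x,y}\,g_x(z)g_y(w).$$
Here $g_x(z)=z^x\,{}_2F_1(x,x;2x;z)$ and $g_0=1$. The coefficients $a_{x,y}$ are nonnegative and $x-y$ is even. Rescale the function so that $\mathcal G(\frac12,\frac12)=1$.

As in Lemma \ref{estimate}, crossing and monotonicity give $0\leq\partial_z\log\mathcal G\leq2h/(z(1-z))$, and likewise in $w$. Since $zg_x'\geq xg_x$, the terms with $x+y\geq\delta$ have sum $O(h)$, locally uniformly. Their tails are uniformly small, because $g_x(z)\leq(z/z')^xg_x(z')$ for $z<z'$. Along a subsequence their coefficients, divided by $h$, converge to a positive measure $\nu$.

The other terms have $x=y\leq h$. For them
$$g_x(z)=1+x\kappa(z)+O(x^2),\qquad\kappa(z)=\log z-\tfrac12\log(1-z).$$
So a subsequence of $(\Phi_{\phi\phi\phi\phi}-1)/h$ converges to an analytic function
$$f={\rm const}+\alpha\big(\kappa(z)+\kappa(w)\big)-2\log(zw)+\int g_x(z)g_y(w)\,d\nu(x,y).$$
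Here $0\leq\alpha\leq1$, and $f(z,w)=f(1-z,1-w)$.

The operator $\mathcal C=z^2\partial_z(1-z)\partial_z$ satisfies $\mathcal Cg_x=x(x-1)g_x$. The operator
$$\mathcal D=z^{-2}\mathcal C^2=\partial_z^2z^2(1-z)^2\partial_z^2-2\partial_zz(1-z)\partial_z$$
is invariant under $z\mapsto1-z$ and kills $1$, $\log z$ and $\log(1-z)$. Thus
$$\mathcal Df=z^{-2}\int x^2(x-1)^2g_x(z)g_y(w)\,d\nu .$$
This function is nondecreasing in $w$. By crossing it is also nonincreasing in $w$. So $\nu$ is supported where $y=0$ or $x\in\{0,1\}$. The same holds with $x$ and $y$ exchanged. Hence $\nu$ is supported on $(1,1)$ and on the points $(x,0)$, $(0,x)$ with $x\geq2$ even.

Now $\partial_z\partial_wf=\nu(1,1)/((1-z)(1-w))$, so crossing forces $\nu(1,1)=0$. Therefore $\partial_zf$ depends on $z$ only and is odd about $\frac12$. In particular $\partial_zf=\partial_z^3f=0$ at $z=\frac12$.

At $z=\frac12$ the operator $\partial_z^3-8\partial_z$ kills $\log z$ and $\log(1-z)$. By the equation $\mathcal Cg_x=x(x-1)g_x$, it sends $g_x$ to $8x(x-1)g_x'(\frac12)$, which is positive for $x\geq2$. So every $\nu(x,0)$ vanishes. The equation $\partial_zf=0$ at $z=\frac12$ then reads $3\alpha=4$. This contradicts $\alpha\leq1$. \epf

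\medskip
\noindent {\em Proof of Theorem \ref{main}:} We may assume $\delta<1$. Put $\delta_1=\delta$ and $\delta_{j+1}=\delta_j'$. By Theorem \ref{gap}, a theory with $c>1$ close enough to $1$ has a primary vector with dimension in $(0,\delta_N)$. Applying Proposition \ref{tower} $N-1$ times gives $N$ increasing dimensions below $\delta$. All these vectors are scalar. \epf

\medskip
\noindent {\em Proof of Corollary \ref{isolated}:} For $c>1$ use Theorem \ref{main}. If $c<1$, then $c=1-\frac6{m(m+1)}$ by \cite{FQS}. For large $m$ the partition function is of type $A$ or $D$ \cite{CIZ}. It then contains the scalar with Kac labels $(3,3)$, whose dimension $\frac4{m(m+1)}$ tends to zero. \epf

\section{Future work and open problems}

\begin{itemize}
\item To finish the proof of the desert conjecture, one has to exclude sequences with $c\to1^+$ and a growing tower of light scalars. The minimal models approach $c=1$ from below in this way, so the sign of $c-1$ must be used. In our proof it enters through the irreducibility of Verma modules.

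\item Find an explicit function of $c-1$ that bounds the gap and tends to zero.

\item ($N=1$ case) Prove the analogous theorem for superconformal theories just above $c=\frac32$. The fusion rules for the modules $L(\frac32,\frac{n^2}2)$ from \cite{Mi} should replace Proposition \ref{fusion}. The odd intertwining operators require a new argument in Lemma \ref{integer}.
\end{itemize}

\end{document}
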